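\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\bM}{\mathbb M}
\newcommand{\bV}{\mathbf V}
\newcommand{\Ob}{\breve O}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spf}{Spf}

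\title{A Kudla--Rapoport formula for general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Kudla--Rapoport formula for the dual pair $(\GL_n,\GL_n)$. For any quadratic extension $F/F_0$ of $p$-adic fields, we intersect mirabolic special cycles in the special fiber of the Rapoport--Zink space of $\mathrm{Res}_{F/F_0}\GL_n$. These numbers compute the derivative of the split Siegel series at every point, and their sum is its second central derivative, with an explicit correction in the wildly ramified case. We also determine the multiplicities of the components of these cycles and the arithmetic intersection numbers of mirabolic special divisors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The conjecture of Kudla and Rapoport \cite{KR} expresses the intersection number of $n$ special divisors on a unitary Rapoport--Zink space as the first central derivative of a local density. Li--Zhang proved it in \cite{LZ} and proved its orthogonal analogue in \cite{LZ2}. He--Li--Shi--Yang \cite{HLSY} treated Kr\"amer models. For recent results and conjectures on other levels and on Hecke translates, see \cite{HZZ,CHLZ,HZ,Ho26}. All of these works concern first central derivatives, for orthogonal groups or for unitary groups at nonsplit places.

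Two problems lead to general linear groups. First, Z.~Zhang \cite{Zh} constructed \emph{mirabolic special divisors} on the Rapoport--Zink space of $\mathrm{Res}_{F/F_0}\GL_n$, for $F/F_0$ unramified quadratic. They restrict to the Kudla--Rapoport divisors on the unitary space. In \cite[\S1.2]{Zh} he posed the general problem of finding analytic formulas for intersection numbers of cycles of this kind, and he proved a twisted arithmetic fundamental lemma as an instance. To our knowledge, the intersection numbers of the mirabolic divisors with one another have not been computed.

Second, Feng--Yun--Zhang \cite{FYZ} proved a \emph{higher Siegel--Weil formula} over function fields. It relates $r$-th derivatives to shtukas with $r$ legs, and split places contribute to it. They point out that for $r>1$ not even a formulation is known over number fields \cite[Remark 1.2]{FYZ}. At a split place the normalized Siegel series is an even function, so the first case to understand is $r=2$.

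In this paper we solve the first problem for mirabolic divisors. We also formulate and prove the local form of the second for $r=2$ at split places. Both results hold for every $n$, every $p$ and every quadratic extension $F/F_0$. We make no global claim.

The closest earlier work on the geometry is that of Helm--Tian--Xiao \cite{HTX}. For $F=\mathbb Q_{p^2}$ they described the components of the supersingular locus of the corresponding $\mathrm U(1,n-1)\times\mathrm U(n-1,1)$ Shimura variety and computed their intersection matrix. Mirabolic cycles of full rank are nonreduced unions of such components, and a main task is to find their multiplicities.

\subsection{Kudla--Rapoport formula for general linear groups}
Let $F_0$ be a finite extension of $\mathbb Q_p$ and let $F/F_0$ be a quadratic field extension. Let $q_0$ and $q$ be the cardinalities of the residue fields of $F_0$ and $F$. Let $\pi$ be a uniformizer of $F$, let $(\pi^\delta)$ be the different of $F/F_0$, and put
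\[
\eps=\max(\delta-1,0).
\]
Thus $\eps=0$ unless $p=2$ and $F/F_0$ is ramified. Let $\Ob$ be the ring of integers of the completed maximal unramified extension of $F$, with residue field $k$.

Let $\cN$ be the Rapoport--Zink space of formal $O_F$-modules of signature $(n-1,1)$, without polarization (Definition \ref{def:N}). It is formally smooth of relative dimension $2n-2$ over $\Ob$. There is an $n$-dimensional $F$-vector space $V$ of special quasi-homomorphisms, and there are special divisors $\cZ(u)$ and $\cZ^*(w)$ for nonzero $u\in V$ and $w\in V^*$. Fix an integer valued function $\deg$ on lattices in $V$ such that $\deg\La'-\deg\La$ is the length of $\La'/\La$ when $\La\subset\La'$. The height of the framing gives a decomposition $\cN=\coprod_{h\in\mathbb Z}\cN^h$ (\S\ref{ss:points}).

Let $L,M\subset V$ be lattices. We will see that $\cZ(L)\cap\cN^h$ and $\cZ^*(M^\vee)\cap\cN^h$ are proper schemes of pure dimension $n-1$. Let $z^h(L)$ and $z^{*h}(M)$ be their fundamental cycles. These are cycles of middle dimension on the special fiber $\cN_k$.

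\begin{definition}
For proper integral subschemes $Y,Y'\subset\cN_k$ of dimension $n-1$, put
\[
\langle Y,Y'\rangle=\chi\big(\cO_Y\otimes^{\mathbb L}_{\cO_{\cN_k}}\cO_{Y'}\big),
\]
and extend bilinearly. For $L\subset M$, define the \emph{intersection polynomial}
\[
\Int(L,M,X)=\sum_{h\in\mathbb Z}\langle z^h(L),z^{*h}(M)\rangle\,X^{h-\deg L}.
\]
\end{definition}

A pair $L\subset M$ is the same as an integral hermitian lattice $L\times M^\vee$ over $O_F\times O_F$. For $m\ge n$, push forward the Haar probability measure under the composition map
\[
\Hom(L,O_F^m)\times\Hom(O_F^m,M)\longrightarrow\Hom(L,M).
\]
The \emph{local density} $\alpha_m(L,M)$ is the density of the resulting measure at the inclusion, with respect to the Haar probability measure. There is a polynomial $\Den(L,M,X)$, the \emph{Siegel series}, such that
\begin{equation}\label{eq:den}
\alpha_m(L,M)=\prod_{i=0}^{n-1}(1-q^{i-m})\cdot\Den(L,M,q^{n-m})
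\end{equation}
(Lemma \ref{lem:den}). Let $d$ be the length of $M/L$.

\begin{definition}
Write $\Den=\Den(L,M,X)$ and $\Den'=\frac{\mathrm d}{\mathrm dX}\Den$. Define
\[
\partial\!\Den(L,M,X)=\frac{X}{1-X}\big(d\cdot\Den-2X\Den'\big)+\eps X\Den'.
\]
\end{definition}

Our main result, proved in \S\ref{sec:main}, is the following.

\begin{theorem}[Kudla--Rapoport formula for $\GL_n$]\label{thm:main}
For all lattices $L\subset M$ in $V$,
\[
\Int(L,M,X)=\partial\!\Den(L,M,X).
\]
\end{theorem}

The even function $W(s)=q^{ds}\Den(L,M,q^{-2s})$ is the normalized Whittaker function of the Siegel Eisenstein series on $\mathrm U(n,n)$ at a split place (cf.\ \cite[\S2]{FYZ}). Substituting $X=q^{-2s}$ gives the following form of the theorem.

\begin{corollary}
If $\eps=0$, then for every $s\in\mathbb C$,
\[
W'(s)=(q^s-q^{-s})\,q^{(d+1)s}\,\Int(L,M,q^{-2s})\cdot\log q.
\]
For arbitrary $F/F_0$, the total intersection number is
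\[
\Int(L,M,1)=\frac{W''(0)}{2(\log q)^2}+\frac{\eps d}{2}\,W(0).
\]
\end{corollary}

\subsection{Multiplicities and arithmetic intersection numbers}
The irreducible components $Y^h(\La)$ of $\cN^h_{\rm red}$ are indexed by the lattices $\La$ with $1\le h-\deg\La\le n$. For a finite $O_F$-module $T$, let $\sigma(T)$ be the number of its submodules. Put
\[
m_j=q_0^{\,j-1}q^{(j-1)(j-2)/2}.
\]

\begin{theorem}[Multiplicity formula]\label{thm:mult}
For every lattice $L\subset V$, the scheme $\cZ(L)$ is a local complete intersection, and
\[
z^h(L)=\sum_{j=1}^n m_j\sum_{\substack{\La\supset L\\ \deg\La=h-j}}\sigma(\La/L)\,[Y^h(\La)].
\]
\end{theorem}

Next we intersect $2n-1$ divisors in the total space $\cN^h$. Put
\[
\vol(\La)=q_0^{-1}q^{\deg\La-h+1},\qquad
\omega(\La)=\begin{cases}1+\eps&\text{if }\deg\La=h,\\1&\text{otherwise.}\end{cases}
\]

\begin{theorem}[Intersections of special divisors]\label{thm:div}
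Let $u_1,\dots,u_r\in V$ and $w_1,\dots,w_t\in V^*$ be nonzero, with $r+t=2n-1$. Let $\mathcal S$ be the set of lattices $\La$ with all $u_i\in\La$ and all $w_i\in\La^\vee$. The Euler characteristic on $\cN^h$ of the derived tensor product of all $\cO_{\cZ(u_i)}$ and $\cO_{\cZ^*(w_i)}$ equals
\begin{align*}
&\sum_{\La\in\mathcal S,\ \deg\La<h}(-\vol\La)^{n-r}&&\text{if the $u_i$ span $V$},\\
&\sum_{\La\in\mathcal S,\ \deg\La\ge h}\omega(\La)(-\vol\La)^{t-n}&&\text{if the $w_i$ span $V^*$}.
\end{align*}
\end{theorem}

Since $r\ge n$ or $t\ge n$, this covers a dense open set of tuples for every $(r,t)$.

\subsection{Strategy and novelty of the proof}
We first show that, for a complete curve $C$, the function $w\mapsto \cZ^*(w)\cdot C$ is minus the Fourier transform of $u\mapsto\cZ(u)\cdot C$. This is an analogue of the local modularity of Li--Zhang \cite{LZ}. We apply it to curves inside $\cZ(L)$, and use linear invariance in the sense of Howard \cite{Ho}. This reduces Theorem \ref{thm:div} to Gross's theorem on canonical liftings. No horizontal cycles have to be analyzed.

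On one component, the intersection function is translation invariant under a lattice. Such invariance was used in \cite[\S4]{HLSY} to control the support of a Fourier transform. Here it places the function in a finite dimensional space, where two support conditions determine it up to a scalar. Comparison with Theorem \ref{thm:div} gives Theorem \ref{thm:mult}. The M\"obius inversion in this step is the passage to primitive densities, as in \cite[\S5]{HLSY}.

Finally, fix $M$ and let $L=L^\flat+O_F\pi^tu$, with $L^\flat$ of rank $n-1$. For large $t$, the intersection number in the special fiber is an affine function of $t$. Its slope is an intersection number in the total space, given by Theorem \ref{thm:div}. Theorem \ref{thm:mult} and a uniqueness lemma show that these slopes determine the function. We do not use the intersection matrix of \cite{HTX}.

\subsection{Notation and terminology}
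\begin{itemize}
\item Lattices have full rank unless we say otherwise. We write $[\La':\La]=\deg\La'-\deg\La$, and $\La^\vee\subset V^*$ is the dual lattice.
\item A bar on an element of $F$ denotes its Galois conjugate. We write $O_F=O_{F_0}[\theta]$, so $\theta-\bar\theta$ has valuation $\delta$. We take $\theta=\pi$ in the ramified case and $\pi\in F_0$ in the unramified case.
\item From \S\ref{ss:cancel} on, $h$ is fixed. All cycles are then taken in $\cN^h$, and we drop $h$ from their notation.
\end{itemize}

\section{General linear Rapoport--Zink spaces and special cycles}

\subsection{RZ spaces}
Let $S$ be an $\Ob$-scheme on which $\pi$ is locally nilpotent. A \emph{strict formal $O_{F_0}$-module} over $S$ is a formal $p$-divisible group $X$ with an $O_{F_0}$-action that induces the structure map on $\Lie X$. By \cite{ACZ} these are equivalent to nilpotent relative displays. In particular there is a covariant crystal with a Hodge sequence
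\[
0\to\Fil\to D(X)\to\Lie X\to0,
\]
and Grothendieck--Messing theory holds for square-zero thickenings.

Let $E/\Ob$ be the Lubin--Tate group of $F$, with $O_F$ acting on $\Lie E$ by the structure map. Let $\bar E$ be the same group with the conjugate action. Put $\mathbb X=E_k^{n-1}\times\bar E_k$.

\begin{definition}\label{def:N}
The functor $\cN$ classifies tuples $(X,\iota,\cF,\rho)$ over $S$, where
\begin{enumerate}
\item $X$ is a strict formal $O_{F_0}$-module of dimension $n$ and relative height $2n$, and $\iota$ extends the action to $O_F$;
\item $\cF\subset\Lie X$ is an $O_F$-stable local direct summand of rank $n-1$, and $O_F$ acts on $\cF$ by the structure map and on $\Lie X/\cF$ by its conjugate;
\item $\rho$ is an $O_F$-linear quasi-isogeny $X\to\mathbb X$ over $S_k$, of any height.
\end{enumerate}
\end{definition}

By \cite[Theorem 2.16 and Proposition 2.9]{RZ}, $\cN$ is a separated formal scheme, locally formally of finite type over $\Ob$. In the unramified case $\cF$ is determined by $\iota$, and the part of height $0$ is the space of \cite{Zh}. In the ramified case $\cF$ is a splitting structure as in \cite{Kr,PR}.

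The module $D=D(X)$ is locally free of rank $n$ over $O_F\otimes_{O_{F_0}}\cO_S$. Let $\Theta=\iota(\theta)$, let $H\subset D$ be the preimage of $\cF$, and put
\[
\bar D=D/(\Theta-\bar\theta)D,\qquad H^-=(\Theta-\theta)H.
\]
Condition (2) says that $(\Theta-\bar\theta)D\subset H$ and $H^-\subset\Fil\subset H$. The map $\Theta-\theta$ embeds $\bar D$ as a direct summand of $D$, so $H^-$ is a direct summand of rank $n-1$. Thus $H$ is given by a hyperplane in the rank $n$ bundle $\bar D$, and $\Fil$ by a line in the rank $n$ bundle $H/H^-$. By Grothendieck--Messing theory, $\cN$ is formally smooth of relative dimension $2n-2$. Define line bundles
\[
\cL=D/H,\qquad\cL^*=(\Fil/H^-)^{-1}.
\]

\subsection{Special cycles}
Put $V=\Hom_{O_F}(E_k,\mathbb X)[1/p]$ and $V^*=\Hom_{O_F}(\mathbb X,E_k)[1/p]$. Composition gives a pairing $V\times V^*\to F$.

\begin{definition}
For $u\in V$, let $\cZ(u)\subset\cN$ be the locus where $\rho^{-1}u$ lifts to a homomorphism $E\to X$ that carries $\Lie E$ into $\cF$. For $w\in V^*$, let $\cZ^*(w)$ be the locus where $w\rho$ lifts to a homomorphism $X\to E$. For a submodule of $V$ or $V^*$, we take the intersection over its elements.
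\end{definition}

These are closed formal subschemes by \cite[Proposition 2.9]{RZ}. In the unramified case the condition on $\Lie E$ is automatic, and we recover the cycles of \cite[\S2.3]{Zh}.

\begin{lemma}\label{lem:ob}
The ideal $J$ of $\cZ(u)$ is locally principal, and $J/J^2$ is a quotient of $\cL^{-1}$. The same holds for $\cZ^*(w)$ and $\cL^*$. If $f$ and $f'$ are local equations of $\cZ(u)$ and $\cZ(\pi u)$, then
\begin{equation}\label{eq:rec}
(f',f^2)=(\pi f,f^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $S\to\cN$ be a square-zero thickening of a point of $\cZ(u)$. The crystal gives an $O_F$-linear map $\tilde u:D(E_S)\to D(X)$. Let $e$ generate $D(E)$ over $O_F\otimes\Ob$. The Hodge filtration of $E$ is generated by $(\Theta-\theta)e$. If $\tilde u(e)\in H$, then $\tilde u$ sends this filtration into $H^-\subset\Fil$, so $u$ lifts. Hence $S$ factors through $\cZ(u)$ exactly when the image $\mathrm{ob}(u)$ of $\tilde u(e)$ in $\cL$ vanishes.

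Apply this to the thickening defined by $J^2$. We obtain a surjection $\cL^{-1}\to J/J^2$, and $J$ is locally principal by Nakayama's lemma. On the same thickening $\mathrm{ob}(\pi u)=\bar\pi\,\mathrm{ob}(u)$, which gives \eqref{eq:rec}.

For $\cZ^*(w)$, the map $\tilde w$ always sends $H^-$ into $(\Theta-\theta)D(E)$. So the obstruction is the induced map $\Fil/H^-\to\Lie E$, and the same argument applies.
\end{proof}

\subsection{Lattice description of points}\label{ss:points}
Let $\bM$ be the relative Dieudonn\'e module of $X$ over $k$. It has operators $\mathbf F$ and $\bV$, and $\Lie X=\bM/\bV\bM$.

In the ramified case, put $\bM_0=\bM$, viewed as an $\Ob$-module through $\iota$, and put $\tau=\iota(\pi)\bV^{-1}$. In the unramified case, write $\bM=\bM_0\oplus\bM_1$, where $O_F$ acts on $\bM_0$ by the conjugate embedding. Here $\mathbf F\bV=\pi$, and we put $\tau=\pi\bV^{-2}$.

In both cases $\bM(E_k)_0$ has a $\tau$-fixed generator. Evaluation at it identifies $V$ with the $\tau$-invariants of $\breve V=\bM(\mathbb X)_0[1/p]$. (In the unramified case this identification is conjugate-linear, which does not affect lattices.) So $V$ has dimension $n$, its dual is $V^*$, and $\GL(V)$ is the group of $O_F$-linear self-quasi-isogenies of $\mathbb X$. The $\tau$-stable lattices in $\breve V$ are the lattices $\breve\La=\Ob\La$. Extend $\deg$ to all lattices in $\breve V$; it is preserved by $\tau$.

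\begin{lemma}\label{lem:points}
The set $\cN(k)$ consists of the pairs $(A,B)$ of lattices in $\breve V$ such that $A$ and $\tau A$ both have colength one in $B$. Such a point lies on $\cZ(u)$ if and only if $u\in A$. It lies on $\cZ^*(w)$ if and only if $w(B)\subset\Ob$.
\end{lemma}

\begin{proof}
Put $B=\bM_0$, and let $A\subset B$ be the preimage of $\cF$.

In the unramified case $A=\bV\bM_1$. The module $B\oplus\bV^{-1}A$ is stable under $\mathbf F$ and $\bV$ exactly when both $A$ and $\tau A$ lie between $\pi B$ and $B$. In the ramified case the conditions are $\bV B\subset A\subset B$ and $\iota(\pi)A\subset\bV B$; they imply stability under $\mathbf F$. In both cases $A$ has colength one, and then the conditions are equivalent to $\tau A\subset B$. The last two assertions follow by evaluating on the generator of $\bM(E_k)_0$.
\end{proof}

Let $\cN^h$ be the open and closed part of $\cN$ where $\deg B=h$.

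\subsection{A geometric cancellation law}\label{ss:cancel}

\begin{lemma}\label{lem:cancel}
Let $e_1,\dots,e_n$ be a basis of a lattice $\La$, with dual basis $e_i^*$. Then
\[
\cN'=\bigcap_{i<n}\big(\cZ(e_i)\cap\cZ^*(e_i^*)\big)
\]
is isomorphic to $\Spf\Ob$. If $\deg\La<h$, then $\cN'\cap\cZ(e_n)$ has length $h-\deg\La$. If $\deg\La\ge h$, then $\cN'\cap\cZ^*(e_n^*)$ has length $\deg\La-h+1+\eps$.
\end{lemma}

\begin{proof}
On $\cN'$ we have splittings $X=E^{n-1}\times X'$ and $\cF=\Lie E^{n-1}$. They identify $\cN'$ with one component of the space for $n=1$. That component is $\Spf\Ob$, with $X'\cong\bar E$. So $e_n$ and $e_n^*$ become conjugate-linear elements of the quaternion algebra $R[1/p]$, where $R=\mathrm{End}_{O_{F_0}}(E_k)$.

Let $j$ generate the conjugate-linear elements of $R$ over $O_F$. By Gross \cite[Proposition 3.3]{Gr},
\[
\mathrm{End}_{O_{F_0}}(E\otimes\Ob/\pi^m)=O_F+\pi^{m-1}R.
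\]
If $F/F_0$ is unramified, then $R=O_F\oplus O_Fj$. If it is ramified, then $j$ is a unit, and the projection $F\oplus Fj\to Fj$ is $x\mapsto(\pi-\bar\pi)^{-1}(\pi x-x\pi)$. Conjugation by $\pi$ is nontrivial on the residue field of $R$, so this projection maps $R$ onto $\pi^{1-\delta}O_Fj$. In both cases, for $c\ge0$, the element $\pi^cj$ lifts to $\Ob/\pi^{c+1+\eps}$ and no further.

Up to a unit, $e_n^*=\pi^cj$ with $c=\deg\La-h$. This proves the last assertion. In the unramified case $e_n=\pi^cj$ with $c=h-\deg\La-1$, which gives the stated length.

In the ramified case $e_n=\pi^cj$ with $c=h-\deg\La$. Let $x$ be the image of $\tilde e_n(e)$ in $\Lie X'$ over $\Ob/\pi^{c+\delta+1}$. The obstruction to lifting the homomorphism is $(\bar\theta-\theta)x$, and it has valuation exactly $c+\delta$. So $x$ has valuation $c$. Within the lifting locus, $\cZ(e_n)$ is defined by $x=0$, so it has length $c$.
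\end{proof}

\section{Bruhat--Tits stratification}

\subsection{The strata}
For $F=\mathbb Q_{p^2}$, the components below are those of \cite[\S4]{HTX}.

A \emph{vertex pair of type $m$} is a pair of lattices $\pi\La_+\subset\La_-\subset\La_+$ with $[\La_+:\La_-]=m$ and $\deg\La_-<h\le\deg\La_+$. Put
\[
Y(\La_-,\La_+)=\big(\cZ(\La_-)\cap\cZ^*(\La_+^\vee)\big)_{\rm red}.
\]
Its points are the pairs with $\breve\La_-\subset A\subset B\subset\breve\La_+$. Let $Y^\circ(\La_-,\La_+)$ be the complement in it of the subvarieties attached to the other vertex pairs between $\La_-$ and $\La_+$. Let $\Omega_m\subset\mathbb P^{m-1}_k$ be the complement of the $\mathbb F_q$-rational hyperplanes.

\begin{proposition}\label{prop:strata}
The $Y^\circ(\La_-,\La_+)$ partition $\cN^h_{\rm red}$. For a pair of type $m$, the scheme $Y(\La_-,\La_+)$ is proper and irreducible of dimension $m-1$, and there is a finite surjection $\Omega_m\to Y^\circ(\La_-,\La_+)$.
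\end{proposition}

\begin{proof}
Let $(A,B)$ be a point. Extend the chain $A\subset B$ upwards by $C\mapsto C+\tau C$ and downwards by $C\mapsto C\cap\tau^{-1}C$. Stop at a $\tau$-stable lattice at each end. This happens because $A$ and $B$ lie between two $\tau$-stable lattices.

Suppose that $C$ and $\tau C$ have colength one in $C'$. Then $\tau C\subset C'\cap\tau C'$ and $C+\tau^{-1}C\subset\tau^{-1}C'$. By induction, every step of the chain therefore has length one. We get
\[
C_0\subset C_1\subset\dots\subset C_m,\qquad\tau C_i\subset C_{i+1},
\]
where only $C_0$ and $C_m$ are $\tau$-stable. It follows that $C_m=\sum_i\tau^iC_1$, and hence $\pi C_m\subset C_0$. Also, $C_0$ is the largest $\tau$-stable lattice in $A$, and $C_m$ is the smallest one containing $B$. This proves the first assertion.

Now fix a vertex pair of type $m$, and put $j=h-\deg\La_-$. Let $\mathfrak F$ be the variety of complete flags $C_\bullet$ in $\breve\La_+/\breve\La_-$ with $\tau C_i\subset C_{i+1}$. It is the closure of the Coxeter variety of $\GL_m$, which is the locus where no $C_i$ with $0<i<m$ is $\tau$-stable. That locus is $\Omega_m$ by \cite[\S2.2]{DL}. So $\mathfrak F$ is projective and irreducible of dimension $m-1$.

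Over the perfection of $\mathfrak F$, the preimages of $C_{j-1}$ and $C_j$ define a relative Dieudonn\'e module as in Lemma \ref{lem:points}. This gives a morphism $\mathfrak F^{\rm perf}\to\cN_{\rm red}$. The target is locally of finite type, so the morphism factors through one copy of $\mathfrak F$ in the Frobenius tower.

By the construction of the chain, the image is $Y(\La_-,\La_+)$: a shorter chain can be completed by $\tau$-stable lattices. The preimage of $Y^\circ(\La_-,\La_+)$ is $\Omega_m$. On it the morphism is proper and injective, hence finite.
\end{proof}

Consequently, the irreducible components of $\cN^h_{\rm red}$ are the
\[
Y(\La)=Y(\La,\pi^{-1}\La),\qquad h-n\le\deg\La<h.
\]
They have dimension $n-1$, and $Y(\La)\subset\cZ(u)$ if and only if $u\in\La$.

\subsection{Special cycles are complete intersections}

\begin{proposition}\label{prop:lci}\hfill
\begin{enumerate}
\item For lattices $L$ and $M$, both $\cZ(L)$ and $\cZ^*(M^\vee)$ are proper schemes over some $\Ob/\pi^t$.
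\item For linearly independent $u_1,\dots,u_r$, the equations of the $\cZ(u_i)$ form a regular sequence at each common zero. For $u\ne0$, $\cZ(u)$ is a Cartier divisor with normal bundle $\cL$. The same holds for $\cZ^*$ and $\cL^*$.
\item If $L^\flat$ has rank $n-1$, then $\cZ(L^\flat)$ is flat over $\Ob$, and $\cZ(L^\flat)_k$ is a scheme of pure dimension $n-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) On either cycle there is an $O_F$-linear isogeny $E^n\to X$ of fixed height. Its kernel determines $(X,\iota,\rho)$, and finite locally free subgroups of $E^n$ of fixed order form a projective scheme. So the cycle is projective modulo each power of $\pi$.

If $\pi$ were not nilpotent on it, it would have a point over a finite extension of $\Ob$. There the isogeny would give $(\Lie E^n)[1/p]\cong(\Lie X)[1/p]$. This contradicts the signature condition.

(2) By (1) and Proposition \ref{prop:strata}, the local rings of $\cZ(L)$ have dimension at most $n-1$. At a closed point they are quotients of regular local rings of dimension $2n-1$ by $n$ elements, so these elements form a regular sequence. For general $r$, complete $u_1,\dots,u_r$ to a basis of $V$ by vectors in the lattice $A$ of the given point. The normal bundle is given by Lemma \ref{lem:ob}. The proof for $\cZ^*$ is the same.

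(3) Suppose that the ideal $I$ of $\cN_{\rm red}$ is not nilpotent in the complete local ring of $\cZ(L^\flat)_k$ at some closed point. Then there is a local homomorphism from this ring to $k[[x]]$ that does not kill $I$. Let $X$ be the resulting group over $k[[x]]$.

The isocrystal of its geometric generic fiber contains that of $E^{n-1}$. The quotient has rank one for the $F$-action, so it is isoclinic. Comparing heights and dimensions shows that its slope is that of $E$. Hence $X$ is isoclinic.

An isoclinic $p$-divisible group over $k[[x]]$ is isogenous to a constant one \cite{OZ}. By rigidity of quasi-isogenies, $\Spf k[[x]]$ then factors through $\cZ(L)$ for a small enough lattice $L$. By (1), $I$ maps to zero, a contradiction.

Thus $\cZ(L^\flat)_k$ is a scheme of dimension at most $n-1$. As in (2), the $n-1$ equations and $\pi$ form a regular sequence.
\end{proof}

\subsection{Two families of projective spaces}
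For $\deg M=h$, let $P_M=Y(\pi M)$; this is the locus $B=\breve M$. For $\deg\La=h-1$, let $P_\La=Y(\La)$; this is the locus $A=\breve\La$.

\begin{lemma}\label{lem:P}\hfill
\begin{enumerate}
\item We have $P_M\cong\mathbb P^{n-1}$, with $\cL=\cO(1)$ and $\cL^*=\cO(-q/q_0)$. For $u\in M\setminus\pi M$, the scheme $\cZ(u)\cap P_M$ is a hyperplane.
\item We have $P_\La\cong\mathbb P^{n-1}$, with $\cL^*=\cO(1)$ and $\cL=\cO(-q_0)$. For $w\in\La^\vee\setminus\pi\La^\vee$, the scheme $\cZ^*(w)\cap P_\La$ is a hyperplane.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point $(A,B)$ we have $\bar D=B/\pi B$ and $\cL=B/A$. The space $H/H^-$ is $A/\pi A$ in the ramified case and $\bV^{-1}A/\pi\bV^{-1}A$ in the unramified case. In both cases $\Fil/H^-=\bV B/\bV\tau A$.

(1) On $P_M$ there is an isogeny $X\to E\otimes M$. It identifies $\bar D$ with the constant bundle with fiber $\breve M/\pi\breve M$. The quotient $\cL$ then defines a proper bijective morphism $P_M\to\mathbb P^{n-1}$.

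Consider a tangent vector with zero image. Along it $H$ is constant, for the trivialization given by the crystal. The line $\Fil/H^-$ lies in the kernel of $H/H^-\to\Lie(E\otimes M)$, which is a constant map of rank $n-1$. So $\Fil$ is constant too, and the tangent vector is zero. Hence the morphism is an isomorphism.

The scheme $\cZ(u)\cap P_M$ is contained in the hyperplane where $u$ maps to zero in $\cL$. It has the same points, so it equals this hyperplane.

Finally, we use $\tau B=B$ and check on fibers. In the ramified case $\Theta$ induces $\cL\cong\Fil/H^-$. In the unramified case the linearization of $\mathbf F$ induces $\cL^{q_0}\cong\Fil/H^-$.

(2) On $P_\La$, the isogeny $E\otimes\La\to X$ induces $\Lie(E\otimes\La)\cong H/H^-$. The line $\Fil/H^-$ defines a proper bijective morphism $P_\La\to\mathbb P^{n-1}$.

Along any tangent vector $H$ is constant, since its image in $\bar D$ contains the image of $\bar D(E\otimes\La)$, which has rank $n-1$. So the morphism is injective on tangent vectors, and it is an isomorphism. The assertion on $\cZ^*(w)$ follows as in (1). Since $\tau A=A$, the linearization of $\bV$ induces $\cL\cong(\Fil/H^-)^{q_0}$.
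\end{proof}

\section{Fourier transform: the geometric side}

In intersection products, $\cZ(u)$ and $\cZ^*(w)$ stand for the associated line bundles. For $u=0$ and $w=0$ they stand for $\cL$ and $\cL^*$. If a coherent sheaf $\mathcal G$ on a proper scheme has support of dimension at most $r$, then
\[
\chi\Big(\mathcal G\cdot\prod_{i=1}^r(1-\mathcal M_i^{-1})\Big)
\]
is the intersection number of the line bundles $\mathcal M_1,\dots,\mathcal M_r$ with the $r$-cycle of $\mathcal G$. We use this standard fact freely.

\subsection{Translation invariance}
Both lemmas below also hold for $\cZ^*$ and $\cL^*$, with the same proofs.

\begin{lemma}\label{lem:trans}
Let $Y\subset\cZ(u')$ be an integral closed subscheme. For every $u\in V$, the line bundles $\cZ(u)$ and $\cZ(u+u')$ are isomorphic on $Y$.
\end{lemma}

\begin{proof}
We have $Y\cap\cZ(u)=Y\cap\cZ(u+u')$ as schemes. If this is all of $Y$, both bundles are $\cL|_Y$. Otherwise it is a Cartier divisor on $Y$ that defines both.
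\end{proof}

\begin{lemma}\label{lem:lin}
Let $L'=L+O_Fu_1+\dots+O_Fu_{n-1}$. Then
\[
z(L)\cdot\cZ(u_1)\cdots\cZ(u_{n-1})=z(L')\cdot\cL^{n-1}.
\]
\end{lemma}

\begin{proof}
We add one vector $u$ at a time. It suffices to prove
\[
[\cO_{\cZ(L)}](1-\cZ(u)^{-1})=[\cO_{\cZ(L+O_Fu)}](1-\cL^{-1})
\]
in the Grothendieck group of coherent sheaves on $\cZ(L)$. This is clear if $u\in L$.

Otherwise, choose a basis $e_1,\dots,e_n$ of $L$ with $e_n=\pi^cu$ and $c>0$. Consider the Koszul complex of the $n+1$ divisors $\cZ(e_1),\dots,\cZ(e_n),\cZ(u)$. Both $(e_1,\dots,e_n)$ and $(e_1,\dots,e_{n-1},u)$ give regular sequences. Computing the class of the complex with the first gives the left side. Computing it with the second gives the right side, because $\cZ(e_n)$ restricts to $\cL$ on $\cZ(u)$.
\end{proof}

\subsection{Local modularity}
Let $\psi$ be a character of $F$ with conductor $O_F$. Give $V$ the Haar measure $\vol$ of the introduction, and put $\widehat\varphi(w)=\int_V\varphi(u)\psi(w(u))\,du$. Then $\widehat{1_\La}=\vol(\La)1_{\La^\vee}$.

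\begin{theorem}\label{thm:mod}
Let $C$ be a finite linear combination of complete curves in $\cN^h_{\rm red}$. Then $\varphi(u)=\cZ(u)\cdot C$ is a Schwartz function on $V$, and
\[
\cZ^*(w)\cdot C=-\widehat\varphi(w).
\]
\end{theorem}

\begin{proof}
For $m\ge3$, the variety $\Omega_m$ is open in $\mathbb A^{m-1}$, so $\mathrm{CH}_1(\Omega_m)=0$. By Proposition \ref{prop:strata}, $\mathrm{CH}_1(Y^\circ(\La_-,\La_+))_{\mathbb Q}=0$ for a pair of type $m\ge3$. The localization sequence shows that a curve in $Y(\La_-,\La_+)$ is rationally equivalent, with rational coefficients, to a cycle on strata of smaller type. By induction we may assume that $C$ is a closed stratum of type $2$. It then lies in some $P_M$ or $P_\La$. Let $c$ be its degree there.

By Lemmas \ref{lem:points} and \ref{lem:P}, the pair of functions $(\cZ(u)\cdot C,\ \cZ^*(w)\cdot C)$ is
\[
c\,\big(1_M,\ -(q/q_0)1_{M^\vee}\big)\qquad\text{or}\qquad c\,\big(-q_01_\La,\ 1_{\La^\vee}\big).
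\]
Since $\vol M=q/q_0$ and $\vol\La=1/q_0$, the identity holds in both cases.
\end{proof}

Let $z$ be a finite linear combination of the $Y(\La)$. For a finitely supported function $\kappa$ on lattices and for $0\le r\le n-1$, consider the identity of functions
\begin{equation}\label{eq:rep}
z\cdot\prod_{i=1}^r\cZ(u_i)\prod_{i=1}^{n-1-r}\cZ^*(w_i)
=\sum_\La\kappa(\La)(-\vol\La)^{-r}\prod_i1_\La(u_i)\prod_i1_{\La^\vee}(w_i).
\end{equation}

\begin{corollary}\label{cor:rep}
If \eqref{eq:rep} holds for one $r$, then it holds for all $r$.
\end{corollary}

\begin{proof}
Intersect $z$ with $n-2$ of the divisors. Apply Theorem \ref{thm:mod} and Fourier inversion in the remaining variable.
\end{proof}

In this situation we say that $\kappa$ \emph{represents} $z$.

\subsection{Proof of Theorem \ref{thm:div}}
The elements of $\GL(V)$ with unit determinant act on $(\cN^h,\cL)$. They permute the lattices of a given degree transitively. So $z(L')\cdot\cL^{n-1}$ depends only on $\deg L'$, and it vanishes if $\deg L'\ge h$. By descending induction on the degree, there is a function $\beta$ on $\mathbb Z$, vanishing on integers $\ge h$, such that
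\[
z(L')\cdot\cL^{n-1}=\sum_{\La\supset L'}\beta(\deg\La).
\]
Lemma \ref{lem:lin} gives
\[
z(L)\cdot\cZ(u_1)\cdots\cZ(u_{n-1})=\sum_{\La\supset L}\beta(\deg\La)\prod_i1_\La(u_i).
\]
By Corollary \ref{cor:rep}, $z(L)$ is represented by a function of the form $1_{L\subset\La}\cdot\gamma(\deg\La)$. Here $\gamma$ is independent of $L$ and vanishes on integers $\ge h$.

To find $\gamma$, let $\deg L<h$ and choose a basis $e_i$ of $L$. Take $r=0$ and $w_i=e_i^*$ for $i<n$ in \eqref{eq:rep}. The scheme $\cZ(L)$ is Cohen--Macaulay of dimension $n-1$. So the left side is the length $h-\deg L$ found in Lemma \ref{lem:cancel}. The lattices on the right side are the $L+O_F\pi^{-i}e_n$ with $i\ge0$. Hence
\[
\sum_{i\ge0}\gamma(\deg L+i)=h-\deg L,
\]
and $\gamma=1$ on all integers $<h$. We have shown that
\begin{equation}\label{eq:zL}
z(L)\text{ is represented by the indicator function of }\{\La\supset L:\deg\La<h\}.
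\end{equation}

The same argument with sublattices of $M$ shows that $z^*(M)\cdot\prod_i\cZ(u_i)$ has the form $\sum_{\La\subset M}\gamma^*(\deg\La)\prod_i1_\La(u_i)$, where $\gamma^*$ vanishes on integers $<h$. This time Lemma \ref{lem:cancel} gives $\sum_{i\ge0}\gamma^*(\deg M-i)=\deg M-h+1+\eps$ for $\deg M\ge h$. Hence
\begin{equation}\label{eq:zM}
z^*(M)\cdot\cZ(u_1)\cdots\cZ(u_{n-1})=\sum_{\La\subset M,\ \deg\La\ge h}\omega(\La)\prod_i1_\La(u_i).
\end{equation}

In Theorem \ref{thm:div}, suppose that the $u_i$ span $V$. Then $n$ of them form a basis of a lattice $L$. By Proposition \ref{prop:lci}, the derived tensor product of their structure sheaves is $\cO_{\cZ(L)}$. The first formula follows from \eqref{eq:zL}, applied to the other $n-1$ divisors. The second follows in the same way from \eqref{eq:zM} and Corollary \ref{cor:rep}. \qed

\section{Lattice counting: the analytic side}

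\subsection{Local densities}

\begin{lemma}\label{lem:den}
Let $c_i$ be the number of submodules of $M/L$ of length $i$. Then $c_i=c_{d-i}$, and \eqref{eq:den} holds with $\Den(L,M,X)=\sum_ic_iX^i$.
\end{lemma}

\begin{proof}
This is well known; we recall the argument. The symmetry follows from duality for finite $O_F$-modules. The maps $x:O_F^m\to M$ whose image is a given lattice $\La$ have measure $q^{-m[M:\La]}\prod_{i<n}(1-q^{i-m})$. For such an $x$, the composite $xy$ is uniformly distributed on $\Hom(L,\La)$. Its density near the inclusion is $q^{n[M:\La]}$ if $L\subset\La$, and zero otherwise. Now sum over $\La$.
\end{proof}

\subsection{M\"obius inversion}
Functions on isomorphism classes of finite $O_F$-modules form an algebra under
\[
(a*b)(T)=\sum_{T'\subset T}a(T')\,b(T/T').
\]
It is commutative by duality. It acts on the functions $\Phi$ on lattices that vanish in large degree, by $(a*\Phi)(L)=\sum_{\La\supset L}a(\La/L)\Phi(\La)$.

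Let $\zeta$ be the constant function $1$, so that $\sigma=\zeta*\zeta$. By the $q$-binomial theorem, the inverse $\mu$ of $\zeta$ is given by
\[
\mu(T)=\begin{cases}(-1)^iq^{i(i-1)/2}&\text{if }T\cong(O_F/\pi)^i,\\0&\text{otherwise.}\end{cases}
\]

Put $\mathbf e_\La(w_1,\dots,w_{n-1})=\prod_i1_{\La^\vee}(w_i)$. For every lattice $\La$,
\begin{equation}\label{eq:mob}
\sum_{\La'\supset\La}\mu(\La'/\La)\,\mathbf e_{\La'}=0.
\end{equation}
Indeed, we may assume that all $w_i\in\La^\vee$. The left side is then the sum of $\mu$ over the subspaces of their common kernel in $\pi^{-1}\La/\La$, and this kernel is nonzero.

The relation \eqref{eq:mob} involves $n+1$ consecutive degrees. The next lemma shows that there is no shorter relation.

\begin{lemma}\label{lem:unique}
Let $g$ be a finitely supported function on lattices, supported in $n$ consecutive degrees. If $\sum_\La g(\La)\prod_{i=1}^{n-1}1_\La(u_i)$ vanishes on $V^{n-1}$, then $g=0$. Dually, if $\sum_\La g(\La)\mathbf e_\La=0$, then $g=0$.
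\end{lemma}

\begin{proof}
Consider the Schwartz function $\sum_\La g(\La)\prod_{i=1}^n1_\La(u_i)$ on $V^n$. It vanishes on linearly dependent tuples, since their $O_F$-span has $n-1$ generators. So its support is a compact set of bases. Therefore $f=\zeta*g$ is nonzero on only finitely many lattices.

Suppose $f\ne0$. Choose $L_1$ of largest degree and $L_2$ of smallest degree in its support. From $g=\mu*f$ we get
\[
g(L_1)=f(L_1)\ne0,\qquad g(\pi L_2)=\mu(L_2/\pi L_2)f(L_2)\ne0.
\]
But $\deg L_1-\deg\pi L_2\ge n$, a contradiction. For the second assertion, apply the first to $V^*$.
\end{proof}

\subsection{Admissible functions and their slopes}

\begin{definition}
A function $\Phi$ on lattices is \emph{admissible} if $\Phi=\sigma*g$, where $g$ is finitely supported in degrees $h-n,\dots,h-1$. For $L^\flat$ of rank $n-1$ and $u\notin L^\flat\otimes F$, put $L_t=L^\flat+O_F\pi^tu$. If $\Phi(L_{t+1})-\Phi(L_t)$ is constant for $t\gg0$, we call its value the \emph{slope} of $\Phi$ at $(L^\flat,u)$.
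\end{definition}

\begin{lemma}\label{lem:slope}
An admissible function has a slope at every $(L^\flat,u)$, and it is determined by these slopes.
\end{lemma}

\begin{proof}
Put $V^\flat=L^\flat\otimes F$. Let $\La\supset L^\flat$ and $T=(\La\cap V^\flat)/L^\flat$. For large $t$ we have $\La/L_t\cong T\oplus O_F/\pi^{t+c}$, with $c$ constant. Sort submodules by their intersection with $T$ and their image in the second factor. This gives
\[
\sigma(T\oplus O_F/\pi^m)=\sum_{T'\subset T}\sum_{i=0}^m\big|(T/T')[\pi^i]\big|.
\]
So the slope of $\sigma*g$ exists and equals
\[
\sum_{\La\supset L^\flat}\nu\big((\La\cap V^\flat)/L^\flat\big)\,g(\La),\qquad\text{where }\nu(T)=\sum_{T'\subset T}|T/T'|.
\]

Suppose that all slopes vanish. Since $\nu(0)=1$, descending induction on $L^\flat\subset V^\flat$ gives $\sum_{\La\cap V^\flat=L^\flat}g(\La)=0$. Hence $\sum_{\La\supset L^\flat}g(\La)=0$ for every $L^\flat$. Thus the first function in Lemma \ref{lem:unique} vanishes on independent tuples, and by continuity on all tuples. So $g=0$.
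\end{proof}

\begin{proposition}\label{prop:an}
Fix $M$, and put
\[
\Psi(L)=\sum_{L\subset\La\subset M,\ \deg\La\ge h}\big(\omega(\La)[\La:L]-[M:\La]\big).
\]
\begin{enumerate}
\item For $L\subset M$, $\Psi(L)$ is the coefficient of $X^{h-\deg L}$ in $\partial\!\Den(L,M,X)$.
\item The slope of $\Psi$ at $(L^\flat,u)$ is the sum of $\omega(\La)$ over $L^\flat\subset\La\subset M$ with $\deg\La\ge h$.
\item $\Psi$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $a=h-\deg L$. Since $\sum_i(2i-d)c_i=0$, for $L\subset M$ we have
\[
\Psi(L)=\sum_{i\ge a}(2i-d)c_i+\eps ac_a=\sum_{i<a}(d-2i)c_i+\eps ac_a.
\]
This proves (1). It also shows that $\Psi$ vanishes in degrees $\ge h$. Only finitely many $\La\subset M$ have $\deg\La\ge h$, so (2) follows from the definition.

For (3), put $g=\mu*\mu*\Psi$. It vanishes in degrees $\ge h$. Let $\ell$ be the operator of multiplication by the length of a module. It is a derivation for $*$. Applying it to $\mu*\zeta=1$ gives
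\[
\mu*\mu*\ell(\zeta)=-\ell(\mu),\qquad\text{while}\qquad\mu*\mu*\zeta=\mu.
\]
Therefore
\[
g(L)=-\sum_{L\subset\La\subset M,\ \deg\La\ge h}\mu(\La/L)\big(\omega(\La)[\La:L]+[M:\La]\big).
\]
A nonzero term has $\pi\La\subset L\subset\La$. So $g$ is finitely supported in degrees $\ge h-n$.
\end{proof}

\section{Multiplicities of special cycles}

\begin{proposition}\label{prop:Y}
Let $\deg\La=h-j$ with $1\le j\le n$. Then $m_j[Y(\La)]$ is represented by the function equal to $\mu(\La'/\La)$ on the lattices $\La'\supset\La$ of degree $<h$, and to zero elsewhere.
\end{proposition}

\begin{proof}
Write $Y=Y(\La)$ and $\phi(w_1,\dots,w_{n-1})=Y\cdot\prod_i\cZ^*(w_i)$. In this proof, $\La'$ runs over lattices between $\La$ and $\pi^{-1}\La$.

The function $\phi$ vanishes unless all $w_i\in\La^\vee$. By Lemma \ref{lem:trans}, it is invariant under translation of each $w_i$ by $\pi\La^\vee$. It is also invariant under $w_2\mapsto w_2+cw_1$ for $c\in O_F$. To see this, represent $Y\cdot\cZ^*(w_1)$ by a cycle on $\cZ^*(w_1)$ and apply the same lemma. Hence $\phi$ is invariant under $\GL_{n-1}(O_F)$. So it depends only on the span $U$ of the $w_i$ in $\La^\vee/\pi\La^\vee$.

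At a point of $Y\cap\bigcap_i\cZ^*(w_i)$, the space $U$ annihilates the $j$-dimensional space $B/\breve\La$. So $\phi=0$ if $\dim U>n-j$. By M\"obius inversion, $\phi$ is a linear combination of the $\mathbf e_{\La'}$ with $\deg\La'\ge h$.

In the same way, $Y\cdot\prod_i\cZ(u_i)$ is supported on $(\pi^{-1}\La)^{n-1}$ and depends only on the span of the $u_i$ modulo $\La$. It vanishes if this span has dimension greater than $\dim A/\breve\La=j-1$. So it is a linear combination of the $\prod_i1_{\La'}(u_i)$ with $\deg\La'<h$. By Corollary \ref{cor:rep}, $\phi$ is therefore also a linear combination of the $\mathbf e_{\La'}$ with $\deg\La'<h$.

The two expressions for $\phi$ give a linear relation among the $\mathbf e_{\La'}$. Those with $\La'\ne\La$ are linearly independent, because every proper subspace of $\La^\vee/\pi\La^\vee$ is spanned by $n-1$ vectors. So the relation is a multiple of \eqref{eq:mob}. Thus, for some constant $\lambda$,
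\[
\phi=\lambda\sum_{\deg\La'<h}\mu(\La'/\La)\,\mathbf e_{\La'}.
\]

It remains to find $\lambda$. Choose $\La\subset\La_1\subset\La_2\subset\pi^{-1}\La$ with $\deg\La_1=h-1$ and $\deg\La_2=h$. Let $u_1,\dots,u_{j-1}$ generate $\La_1/\La$, and let $w_1,\dots,w_{n-j}$ generate $\La_2^\vee/\pi\La^\vee$. The intersection of $Y$ with these $n-1$ divisors is a nonempty subscheme of $\cZ(\La_1)\cap\cZ^*(\La_2^\vee)$. By Lemma \ref{lem:cancel} it is a reduced point. So $Y$ is regular there, and the intersection number is $1$.

In \eqref{eq:rep} with $r=j-1$, only $\La_1$ contributes. Hence
\[
1=\lambda\,\mu(\La_1/\La)(-q_0)^{j-1}=\lambda m_j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
The first assertion is in Proposition \ref{prop:lci}. Let $z'$ be the cycle on the right side of the formula. By Proposition \ref{prop:Y},
\[
z'\cdot\prod_i\cZ^*(w_i)=\sum_{\substack{\La\supset L\\ \deg\La\ge h-n}}\sigma(\La/L)\sum_{\substack{\La'\supset\La\\ \deg\La'<h}}\mu(\La'/\La)\,\mathbf e_{\La'}.
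\]
For $\deg\La<h-n$ the inner sum vanishes by \eqref{eq:mob}. So we may drop the restriction on $\deg\La$. Since $\sigma*\mu=\zeta$, the result is the sum of the $\mathbf e_{\La'}$ over $\La'\supset L$ with $\deg\La'<h$.

By \eqref{eq:zL}, the cycle $z(L)-z'$ has zero intersection with every product $\prod_i\cZ^*(w_i)$. Proposition \ref{prop:Y} represents this cycle by a function $\kappa$ supported in degrees $h-n,\dots,h-1$. By Lemma \ref{lem:unique}, $\kappa=0$. If $z(L)\ne z'$, choose $\La$ of least degree such that $Y(\La)$ occurs in the difference. Then $\kappa(\La)\ne0$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Intersections in the special fiber}
The following lemma is standard on smooth varieties. We include a proof because $\cN_k$ is a formal scheme.

\begin{lemma}\label{lem:vanish}
Let $Y'\subset\cN_k$ be a proper integral subscheme of dimension $n-1$. Let $\mathcal G$ be a coherent sheaf on a closed subscheme $Z$ of an open neighborhood of $Y'$, with $\dim Z<n-1$. Then $\chi(\mathcal G\otimes^{\mathbb L}_{\cO_{\cN_k}}\cO_{Y'})=0$.
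\end{lemma}

\begin{proof}
We may assume that $Z$ is quasi-compact. The diagonal $\Delta\subset\cN_k\times\cN_k$ is a regular closed immersion of codimension $c=2n-2$. The number in question is $\chi_\Delta(\mathcal G\boxtimes\cO_{Y'})$, where $\chi_\Delta(\mathcal H)=\chi(\mathcal H\otimes^{\mathbb L}\cO_\Delta)$. We show that $\chi_\Delta$ vanishes on all coherent sheaves on $Z\times Y'$, a scheme of dimension $<c$. By d\'evissage, it is enough to find, on each integral closed subscheme $S$, one class of generic rank one on which $\chi_\Delta$ vanishes.

By Riemann--Roch \cite[Corollary 18.3.1]{Fu}, $\sum_i(-1)^i\chi(\bigwedge^i\mathcal E)=0$ for a vector bundle $\mathcal E$ on a proper scheme of dimension less than its rank. If $S\subset\Delta$, apply this to the conormal bundle of $\Delta$ to get $\chi_\Delta(\cO_S)=0$.

Otherwise, let $b:\tilde S\to S$ be the blow-up of $S\cap\Delta$. Its exceptional divisor $G$ is proper of dimension $<c-1$. The derived pullback of $\cO_\Delta$ to $\tilde S$ is locally a Koszul complex on $c$ generators of $\cO(-G)$. Its homology sheaves are therefore the exterior powers of a bundle of rank $c-1$ on $G$. So $\chi_\Delta(Rb_*\cO_{\tilde S})=0$ by the projection formula.
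\end{proof}

\begin{proposition}\label{prop:geo}
Let $L^\flat$ have basis $u_1,\dots,u_{n-1}$, let $u\notin L^\flat\otimes F$, and let $Y'$ be a component of $\cN^h_{\rm red}$. The slope of $L\mapsto\langle z(L),Y'\rangle$ at $(L^\flat,u)$ is $Y'\cdot\cZ(u_1)\cdots\cZ(u_{n-1})$.
\end{proposition}

\begin{proof}
Let $Y$ be a component contained in $\cZ(L^\flat)$. Let $(R,\mathfrak m)$ be the local ring of $\cZ(L^\flat)$ at its generic point. By Proposition \ref{prop:lci}(3), $\pi$ is not a zero divisor in $R$, and $R/\pi$ has finite length $l_Y$.

Let $f_t\in R$ be an equation of $\cZ(\pi^tu)$. For large $t$ we have $f_t\in\mathfrak m$, and then $f_{t+1}\in f_t\mathfrak m$ by \eqref{eq:rec}. So eventually $f_t\in\pi\mathfrak m$. For such $t$, \eqref{eq:rec} and Nakayama's lemma give $(f_{t+1})=(\pi f_t)$. Hence $Y$ has multiplicity $l_Y$ in $z(L_{t+1})-z(L_t)$ for $t\gg0$.

Only finitely many components meet $Y'$. So the slope is
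\[
\sum_Yl_Y\langle Y,Y'\rangle
=\chi\big(\cO_{\cZ(L^\flat)_k}\otimes^{\mathbb L}_{\cO_{\cN_k}}\cO_{Y'}\big)
=\chi\big(\cO_{\cZ(L^\flat)}\otimes^{\mathbb L}_{\cO_\cN}\cO_{Y'}\big).
\]
The first equality follows from Lemma \ref{lem:vanish}, and the second from the flatness of $\cZ(L^\flat)$. By Proposition \ref{prop:lci}(2), the last number is $Y'\cdot\cZ(u_1)\cdots\cZ(u_{n-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $h$ and $M$. For every lattice $L$, put $\Phi(L)=\langle z(L),z^*(M)\rangle$. By Theorem \ref{thm:mult} we have $\Phi=\sigma*g$, where
\[
g(\La)=m_{h-\deg\La}\,\langle Y(\La),z^*(M)\rangle\qquad\text{for }h-n\le\deg\La<h,
\]
and $g=0$ in other degrees. Only finitely many $Y(\La)$ meet the proper scheme $\cZ^*(M^\vee)$. So $\Phi$ is admissible.

By Proposition \ref{prop:geo} and \eqref{eq:zM}, the slope of $\Phi$ at $(L^\flat,u)$ is
\[
\sum_{L^\flat\subset\La\subset M,\ \deg\La\ge h}\omega(\La).
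\]
By Proposition \ref{prop:an}, the admissible function $\Psi$ has the same slopes. Lemma \ref{lem:slope} gives $\Phi=\Psi$. For $L\subset M$, this says that the coefficients of $X^{h-\deg L}$ in $\Int(L,M,X)$ and $\partial\!\Den(L,M,X)$ agree. Since $h$ is arbitrary, the theorem follows. \qed

\begin{example}
Let $n=2$, let $F/F_0$ be unramified, and take $L=\pi M$ and $h=\deg M$. Then $z^*(M)=[P_M]$, and
\[
z(L)=q_0[P_M]+2\sum_\La[P_\La],
\]
where $\La$ runs over the $q+1$ lattices strictly between $L$ and $M$. Theorem \ref{thm:main} gives $\langle P_\La,P_M\rangle=1$ and $\langle z(L),P_M\rangle=2$. Hence $\langle P_M,P_M\rangle=-2q_0$. For $F_0=\mathbb Q_p$, this is the known self-intersection $-2p$ of a supersingular curve on a Hilbert modular surface at an inert prime.
\end{example}

\begin{thebibliography}{CHLZ}

\bibitem[ACZ]{ACZ} T. Ahsendorf, C. Cheng and T. Zink, \emph{$\mathcal O$-displays and $\pi$-divisible formal $\mathcal O$-modules}, J. Algebra 457 (2016).

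\bibitem[CHLZ]{CHLZ} S. Cho, Q. He, C.-h. Lee and Z. Zhang, \emph{Arithmetic Siegel--Weil formulas for unitary Shimura varieties with Iwahori levels}, arXiv:2611.32570.

\bibitem[DL]{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem[FYZ]{FYZ} T. Feng, Z. Yun and W. Zhang, \emph{Higher Siegel--Weil formula for unitary groups: the non-singular terms}, Invent. Math. 235 (2024).

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Gr]{Gr} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986).

\bibitem[HLSY]{HLSY} Q. He, C. Li, Y. Shi and T. Yang, \emph{A proof of the Kudla--Rapoport conjecture for Kr\"amer models}, Invent. Math. 234 (2023).

\bibitem[HZZ]{HZZ} Q. He, Z. Zhang and B. Zhu, \emph{Weighted special cycles on Rapoport--Zink spaces with almost self-dual level}, arXiv:2504.07768.

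\bibitem[HZ]{HZ} Q. He and B. Zhu, \emph{Kudla--Rapoport conjecture for the product of Drinfeld spaces}, arXiv:2612.03101.

\bibitem[HTX]{HTX} D. Helm, Y. Tian and L. Xiao, \emph{Tate cycles on some unitary Shimura varieties mod $p$}, Algebra Number Theory 11 (2017).

\bibitem[Ho1]{Ho} B. Howard, \emph{Linear invariance of intersections on unitary Rapoport--Zink spaces}, Forum Math. 31 (2019).

\bibitem[Ho2]{Ho26} B. Howard, \emph{Arithmetic Siegel--Weil for the spherical Hecke algebra}, arXiv:2609.13435.

\bibitem[Kr]{Kr} N. Kr\"amer, \emph{Local models for ramified unitary groups}, Abh. Math. Sem. Univ. Hamburg 73 (2003).

\bibitem[KR]{KR} S. Kudla and M. Rapoport, \emph{Special cycles on unitary Shimura varieties I. Unramified local theory}, Invent. Math. 184 (2011).

\bibitem[LZ1]{LZ} C. Li and W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).

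\bibitem[LZ2]{LZ2} C. Li and W. Zhang, \emph{On the arithmetic Siegel--Weil formula for GSpin Shimura varieties}, Invent. Math. 228 (2022).

\bibitem[OZ]{OZ} F. Oort and T. Zink, \emph{Families of $p$-divisible groups with constant Newton polygon}, Doc. Math. 7 (2002).

\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{Local models in the ramified case. II. Splitting models}, Duke Math. J. 127 (2005).

\bibitem[RZ]{RZ} M. Rapoport and T. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton, 1996.

\bibitem[Zh]{Zh} Z. Zhang, \emph{Non-reductive special cycles and twisted arithmetic fundamental lemma}, arXiv:2406.00986.

\end{thebibliography}
\end{document}
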